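\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\al}{\boldsymbol{\alpha}}
\newcommand{\be}{\boldsymbol{\beta}}
\newcommand{\ga}{\boldsymbol{\gamma}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\sumstar}{\sideset{}{^\star}\sum}

\begin{document}

\title[Pairs of quadrics and eigenvalue fields]{Pairs of quadrics and the fields of their eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short elementary proof of Munshi's asymptotic formula for the number of integer zeros of a non-singular pair of quadratic forms. The proof works from $9$ variables on and gives a smaller error term.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

Birch's theorem of 1962 \cite{B} counts the integer zeros of a non-singular pair of quadratic forms in $n\geq 14$ variables. For diagonal pairs Cook \cite{C} needed only $n\geq 9$, since the exponential sum then factors into sums in one variable. Progress on general pairs began with the work of Munshi \cite{M}, who reached $n\geq 11$, and it has relied on much heavier tools. We show here that a general pair can be treated almost as easily as a diagonal one.

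Let $Q_i(\mathbf{x})={}^t\mathbf{x}M_i\mathbf{x}$, $i=1,2$, be rational quadratic forms in $n$ variables, with $M_i$ symmetric, and write $\bQ=(Q_1,Q_2)$. As in \cite{M} we assume that
\begin{equation}
\label{hyp}
\det M_2\neq 0\quad\text{and}\quad M_2^{-1}M_1\text{ has $n$ distinct eigenvalues.}
\end{equation}
Every non-singular complete intersection of two quadrics can be defined by such a pair \cite[Proposition~2.1]{R}. Let $W$ be a real smooth function, supported in a fixed cube in $\mathbb{R}^n$, whose partial derivatives of each order $j\geq 0$ are $O_j(H^j)$, where $H\geq 1$. For $B\geq 2$ put
$$
N(B)=\sum_{\substack{\mathbf{m}\in\mathbb{Z}^n\\ \bQ(\mathbf{m})=\mathbf{0}}}W\Bigl(\frac{\mathbf{m}}{B}\Bigr),\qquad
J_0(W)=\lim_{\varepsilon_1,\varepsilon_2\to 0}\frac{1}{4\varepsilon_1\varepsilon_2}\int_{\substack{|Q_1(\mathbf{y})|<\varepsilon_1\\ |Q_2(\mathbf{y})|<\varepsilon_2}}W(\mathbf{y})\dd\mathbf{y},
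$$
and let $\mathfrak{S}$ be the singular series, that is, the product of the $p$-adic densities. Suppose that the support of $W$ avoids the eigenspaces of $M_2^{-1}M_1$. Then Theorem~1 of \cite{M} states that
\begin{equation}
\label{munshi}
N(B)=\mathfrak{S}J_0(W)B^{n-4}+O\bigl(H^2B^{n-5+\varepsilon}+H^{2n}B^{3n/4-41/32+\varepsilon}\bigr).
\end{equation}
The argument there is set up for $n\geq 7$, and the error is smaller than $B^{n-4}$ once $n\geq 11$. We prove the following, with no condition on the position of the support.

\begin{theorem}
\label{mthm}
Assume \eqref{hyp}, and let $W$ be as above. If $n\geq 9$, then
\begin{equation}
\label{main}
N(B)=\mathfrak{S}J_0(W)B^{n-4}+O\bigl(H^{2n}B^{n-4-\kappa+\varepsilon}\bigr),\qquad \kappa=\frac{(n-1)(n-8)}{4n}.
\end{equation}
If $5\leq n\leq 8$, then $N(B)\ll H^{n/2}B^{n/2+\varepsilon}$ and $J_0(W)\ll H^n$. The implied constants depend only on the forms, on $\varepsilon$, on the cube, and on the constants in the bounds for the derivatives of $W$.
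\end{theorem}

Since
$$
n-4-\kappa=\frac{3n}{4}-\frac74-\frac2n<\frac{3n}{4}-\frac{41}{32},
$$
formula \eqref{main} contains \eqref{munshi} for every $n\geq 9$. For $n=11$ the saving in the exponent rises from $1/32$ to $15/22$. For $n=7,8$ the second part of the theorem shows that both $N(B)$ and the main term lie within the error term of \eqref{munshi}, so \eqref{munshi} follows in these cases too.

We know of three earlier routes to an asymptotic formula in $11$ variables. Munshi's proof nests two $\delta$-symbols, and needs bounds for complete exponential sums over varieties as well as subconvexity for Dirichlet $L$-functions. Li, Rydin Myerson and Vishe \cite{LRV} construct a two-dimensional $\delta$-symbol, and obtain $n\geq 10$, or $n\geq 9$ under the generalized Lindel\"of hypothesis. The closest work to ours is that of Kim and Yeon \cite{KY}. They prove an asymptotic formula, with an unspecified power saving, for non-singular systems of $r$ quadratic forms in $n\geq 4r+1$ variables. \emph{The unconditional range $n\geq 9$ is therefore due to them.} They bound the exponential sum by the height of a symplectic lattice, and combine a moment estimate for this height with a pointwise bound on the minor arcs. The moment estimate is the hard part. It is proved by iterating Margulis inequalities as in \cite{EMM}, and these rest on uniform sublevel estimates for polynomial maps into exterior powers, which in turn rest on algebraic dimension bounds.

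Our proof has the same outline as that of \cite{KY}. Its contribution is a direct proof of the moment estimate for two forms. We apply Weyl differencing once, and write the resulting linear inequalities in a basis of eigenvectors. They then ask for fractions $y/x$ in the field $\mathbb{Q}(\theta)$ that approximate $\alpha_1\theta+\alpha_2$, where $\theta$ runs over the eigenvalues. Two such fractions are either equal or well separated, because a non-zero algebraic integer has norm at least $1$ in absolute value. This one observation (Lemma~\ref{cross}) bounds the exponential sum, and also the measure of the set where the sum is large. No ideals, units or reduction theory are needed, and no complete exponential sum has to be analysed. The analytic tools are Poisson summation and Fresnel's integral. The method is special to pairs, since three forms cannot in general be diagonalized together.

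The smooth weight is easily removed, as we show in Section~\ref{sharp}. This extends Theorem~2 of \cite{M}. For the cube $[-1,1]^n$ the result is in \cite{KY}.

\begin{theorem}
\label{thm2}
Assume \eqref{hyp} and $n\geq 9$. There is $\delta>0$ such that for every fixed box $\mathcal{P}=\prod_{i=1}^n[s_i,t_i]$ with $s_i<t_i$ we have
$$
\#\{\mathbf{m}\in\mathbb{Z}^n\cap B\mathcal{P}:\bQ(\mathbf{m})=\mathbf{0}\}=\mathfrak{S}J_0(\mathbf{1}_{\mathcal{P}})B^{n-4}+O(B^{n-4-\delta}).
$$
\end{theorem}

Several ingredients are borrowed. Lemma~\ref{weyl} and the use of a non-zero minor in Lemma~\ref{minor} go back to Davenport \cite{D} and Birch \cite{B}. Diagonalizing a pencil over $\overline{\mathbb{Q}}$ is classical (see \cite{R}), and approximation by fractions from a number field entered the circle method with Siegel \cite{S}. The idea of bounding the measure of a set of large values through gaps between its points is due to Bentkus and G\"otze \cite{BG}. It was carried over to systems by M\"uller \cite{Mu} and Rydin Myerson \cite{RM}, whose theorem for $r$ forms takes $n\geq 9r$. For one form, G\"otze \cite{G} reached five variables by averaging successive minima. As in \cite{RM} and \cite{KY}, we deduce the convergence of the singular series from the estimates used on the minor arcs. For related results see \cite{HBP} on split pairs, \cite{V} on function fields, and \cite{Mo} on number fields.

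\section{Weyl differencing and the eigenvalue fields}
\label{differencing}

Multiplying one of the forms by a positive integer leaves $N(B)$ unchanged, and changes $\mathfrak{S}$ and $J_0(W)$ by reciprocal factors. So we take the $Q_i$ to have integer coefficients, and then the matrices $2M_i$ are integral. We write $e(t)=e^{2\pi it}$, and $|\cdot|$ denotes the maximum norm of a vector. For $\al\in\mathbb{R}^2$ put $M(\al)=\alpha_1M_1+\alpha_2M_2$ and
$$
S(\al)=\sum_{\mathbf{m}\in\mathbb{Z}^n}W\Bigl(\frac{\mathbf{m}}{B}\Bigr)e(\al\cdot\bQ(\mathbf{m})),
\qquad\text{so that}\qquad N(B)=\int_{[0,1]^2}S(\al)\dd\al.
$$
If $F$ is supported in a fixed cube and its derivatives of each order $j$ are $O_j(T^j)$, then integration by parts gives
\begin{equation}
\label{fourier}
\widehat F(\mathbf{u})=\int_{\mathbb{R}^n}F(\mathbf{y})e(-\mathbf{u}\cdot\mathbf{y})\dd\mathbf{y}\ll_A(1+|\mathbf{u}|/T)^{-A}\qquad(A>0).
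\end{equation}

\begin{lemma}
\label{weyl}
Fix $c>0$, and let $\nu(\al)$ be the number of $(\mathbf{h},\mathbf{k})\in\mathbb{Z}^n\times\mathbb{Z}^n$ with $|\mathbf{h}|\leq cB$ and $|2M(\al)\mathbf{h}-\mathbf{k}|\leq c/B$. Then
$$
|S(\al)|^2\ll_c H^nB^n\nu(\al).
$$
\end{lemma}

To see this, put $W_{\mathbf{h}}(\mathbf{y})=W(\mathbf{y}+\mathbf{h}/B)W(\mathbf{y})$. Expanding the square, and then using Poisson summation and \eqref{fourier}, we get
\begin{align*}
|S(\al)|^2&\leq\sum_{|\mathbf{h}|\ll B}\Bigl|\sum_{\mathbf{m}\in\mathbb{Z}^n}W_{\mathbf{h}}\Bigl(\frac{\mathbf{m}}{B}\Bigr)e\bigl(\mathbf{m}\cdot 2M(\al)\mathbf{h}\bigr)\Bigr|\\
&\ll B^n\sum_{|\mathbf{h}|\ll B}\;\sum_{\mathbf{k}\in\mathbb{Z}^n}\Bigl(1+\frac{B|2M(\al)\mathbf{h}-\mathbf{k}|}{H}\Bigr)^{-n-1}.
\end{align*}
Tile $\mathbb{R}^{2n}$ by cubes of side $c$. Taking differences shows that each cube contains at most $\nu(\al)$ of the points $\bigl(\mathbf{h}/B,\,B(2M(\al)\mathbf{h}-\mathbf{k})\bigr)$. Hence the last double sum is
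$$
\ll_c\nu(\al)\sum_{\mathbf{w}\in\mathbb{Z}^n}(1+|\mathbf{w}|/H)^{-n-1}\ll H^n\nu(\al),
$$
which proves Lemma~\ref{weyl}.

\medskip

We now change coordinates. Divide the $n$ eigenvalues $\theta\in\mathbb{C}$ of $M_2^{-1}M_1$ into classes $\Omega$ of conjugates over $\mathbb{Q}$. To a class $\Omega$ of size $d$ belongs the number field $K_\Omega$ of degree $d$ generated by a root of its minimal polynomial. The embeddings $K_\Omega\to\mathbb{C}$ are indexed by the images $\theta\in\Omega$ of this root, and we write them as $x\mapsto x_\theta$. Let $\mathcal{O}_\Omega$ be the ring of integers. It is a free abelian group of rank $d$, and
\begin{equation}
\label{norm}
\prod_{\theta\in\Omega}|x_\theta|\geq 1\qquad\text{for }0\neq x\in\mathcal{O}_\Omega.
\end{equation}
Put $\ell_\theta(\al)=\alpha_1\theta+\alpha_2$, and measure pairs $(x,y)\in\mathcal{O}_\Omega^2$ by the length
$$
\|(x,y)\|_{\al}=\max_{\theta\in\Omega}\,\max\bigl\{|x_\theta|,\;B^2|\ell_\theta(\al)x_\theta-y_\theta|\bigr\}.
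$$
This is the restriction of a vector space norm on $\mathbb{C}^\Omega\times\mathbb{C}^\Omega$. By \eqref{norm}, a non-zero pair has length at least $1$, and at least $B^2$ if $x=0$.

For each class choose a non-zero vector $\mathbf{v}_\Omega\in\mathcal{O}_\Omega^n$ whose conjugates satisfy $M_1\mathbf{v}_\theta=\theta M_2\mathbf{v}_\theta$. Define
$$
\Phi:\mathbb{Z}^n\times\mathbb{Z}^n\to\prod_\Omega\mathcal{O}_\Omega^2,\qquad
\Phi_\Omega(\mathbf{h},\mathbf{k})=\bigl({}^t\mathbf{v}_\Omega\,2M_2\mathbf{h},\;{}^t\mathbf{v}_\Omega\mathbf{k}\bigr).
$$
If $\Phi_\Omega(\mathbf{h},\mathbf{k})=(x,y)$ and $\theta\in\Omega$, the symmetry of the $M_i$ gives
\begin{equation}
\label{diag}
{}^t\mathbf{v}_\theta\,2M_1\mathbf{h}=\theta x_\theta,\qquad
{}^t\mathbf{v}_\theta\bigl(2M(\al)\mathbf{h}-\mathbf{k}\bigr)=\ell_\theta(\al)x_\theta-y_\theta.
\end{equation}
By \eqref{hyp}, the $n$ vectors $\mathbf{v}_\theta$ form a basis of $\mathbb{C}^n$, and so do the $M_2\mathbf{v}_\theta$. Hence
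\begin{equation}
\label{equiv}
\max_\Omega\|\Phi_\Omega(\mathbf{h},\mathbf{k})\|_{\al}\asymp\max\bigl\{|\mathbf{h}|,\;B^2|2M(\al)\mathbf{h}-\mathbf{k}|\bigr\},
\end{equation}
uniformly in $\al$ and $B$. In particular $\Phi$ is injective. Both groups have rank $2n$, so the image of $\Phi$ has finite index.

The next lemma is the separation of fractions mentioned in the introduction. Define $c_1$ by $c_1^{-1}=4\max_\theta(1+|\theta|)$, so that $|\ell_\theta(\be)|\leq|\be|/(4c_1)$ for all $\theta$ and $\be$.

\begin{lemma}
\label{cross}
Let $0<Y_\theta\leq X\leq B/2$ for $\theta\in\Omega$, and let $Y$ be the geometric mean of the $Y_\theta$. Suppose that $(x,y),(x',y')\in\mathcal{O}_\Omega^2$ and $\al,\al'\in\mathbb{R}^2$ satisfy
$$
\|(x,y)\|_{\al}\leq X,\qquad\|(x',y')\|_{\al'}\leq X,\qquad|x_\theta|,|x'_\theta|\leq Y_\theta\quad(\theta\in\Omega).
$$
If $|\al-\al'|\leq c_1/(XY)$, then $x'y=xy'$.
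\end{lemma}

Indeed, we have the identity
$$
(x'y-xy')_\theta=\ell_\theta(\al-\al')x_\theta x'_\theta-x'_\theta\bigl(\ell_\theta(\al)x_\theta-y_\theta\bigr)+x_\theta\bigl(\ell_\theta(\al')x'_\theta-y'_\theta\bigr).
$$
Since $B^2\geq 4X^2\geq 4XY$, it follows that
$$
|(x'y-xy')_\theta|\leq\frac{Y_\theta X}{4XY}+\frac{2Y_\theta X}{B^2}\leq\frac34\cdot\frac{Y_\theta}{Y}.
$$
The product of these bounds over $\theta\in\Omega$ is less than $1$, and Lemma~\ref{cross} follows from \eqref{norm}.

\medskip

Let $X_\Omega(\al)$ be the least $X\in\{1,2,4,\dots\}$ such that either $X>B/2$, or some non-zero pair $(x,y)\in\mathcal{O}_\Omega^2$ has $\|(x,y)\|_{\al}\leq X$. Thus $1\leq X_\Omega(\al)\leq B$, and every non-zero pair has length greater than $X_\Omega(\al)/2$. Write $X_\theta=X_\Omega$ for $\theta\in\Omega$, and set
$$
Z(\al)=\prod_\theta X_\theta(\al),
$$
the product being over all $n$ eigenvalues.

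\begin{lemma}
\label{pointwise}
For all $\al\in\mathbb{R}^2$ we have $S(\al)\ll H^{n/2}B^nZ(\al)^{-1/2}$.
\end{lemma}

For the proof, fix a class $\Omega$ of size $d$ and consider the pairs in $\mathcal{O}_\Omega^2$ of length at most $B/2$. By Lemma~\ref{cross} with $\al'=\al$ and $X=Y_\theta=B/2$, they all lie in a one-dimensional $K_\Omega$-subspace. So they span a real subspace of $\mathbb{C}^\Omega\times\mathbb{C}^\Omega$ of dimension at most $d$. In this subspace, the $\|\cdot\|_{\al}$-balls of radius $X_\Omega(\al)/4$ around the pairs are disjoint, and they lie in the ball of radius $B$ around the origin. Comparing volumes, there are at most $(4B/X_\Omega(\al))^d$ such pairs.

Now fix $c$ so small that, by \eqref{equiv}, every $(\mathbf{h},\mathbf{k})$ counted by $\nu(\al)$ has $\|\Phi_\Omega(\mathbf{h},\mathbf{k})\|_{\al}\leq B/2$ for all $\Omega$. As $\Phi$ is injective, we get $\nu(\al)\leq(4B)^n/Z(\al)$. Together with Lemma~\ref{weyl} this proves Lemma~\ref{pointwise}.

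\section{The mean value}
\label{meanvalue}

This section is devoted to the following estimate.

\begin{proposition}
\label{moment}
We have
$$
\int_{[0,1]^2}Z(\al)^{-4/n}\dd\al\ll B^{-4}(\log B)^{2n}.
$$
\end{proposition}

It implies that $\nu(\al)^{4/n}$ has mean value $O((\log B)^{2n})$, and it takes the place of the moment estimate of \cite{KY}. We first show that a set with gaps in each of the directions $\ell_\theta$ is small.

\begin{lemma}
\label{gaps}
Let $E\subset[0,1]^2$ be a Borel set. Suppose that for each eigenvalue $\theta$ there are $\eta_\theta>0$ and $0<\rho_\theta\leq 1$ such that
\begin{equation}
\label{gap}
\al,\al'\in E,\quad|\al-\al'|\leq\rho_\theta\quad\Longrightarrow\quad|\ell_\theta(\al-\al')|\leq\eta_\theta.
\end{equation}
Then $\meas(E)\ll\prod_\theta(\eta_\theta/\rho_\theta)^{2/n}$.
\end{lemma}

It is enough to prove that
\begin{equation}
\label{two}
\meas(E)\ll\frac{\eta_\theta}{\rho_\theta}\cdot\frac{\eta_{\theta'}}{\rho_{\theta'}}\qquad(\theta\neq\theta'),
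\end{equation}
since we may then take the two smallest of the $n$ ratios. Assume that $\rho_{\theta'}\leq\rho_\theta$. There are real linear coordinates $s,t$ on $\mathbb{R}^2$, depending only on $\theta$ and $\theta'$, with $s(\be)\ll|\ell_\theta(\be)|$ and $t(\be)\ll|\ell_{\theta'}(\be)|$. Indeed, if $\theta$ is real we take $s=\ell_\theta$. If it is not, then $|\ell_\theta(\be)|\gg|\be|$ and any linear form will do. The same applies to $t$, and $\ell_\theta,\ell_{\theta'}$ are not proportional.

Cut $[0,1]^2$ into $O(\rho_\theta^{-2})$ squares of side at most $\rho_\theta$, and let $E'$ be the part of $E$ in one of them. By \eqref{gap}, the values of $s$ on $E'$ lie in an interval of length $O(\eta_\theta)$. A line on which $s$ is constant meets the square in a segment, which we cut into $O(\rho_\theta/\rho_{\theta'})$ pieces of diameter at most $\rho_{\theta'}$. On each piece, the values of $t$ at points of $E'$ lie in an interval of length $O(\eta_{\theta'})$. By Fubini's theorem, $\meas(E')\ll\eta_\theta\eta_{\theta'}\rho_\theta/\rho_{\theta'}$. Summing over the squares gives \eqref{two}, and hence Lemma~\ref{gaps}.

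\begin{lemma}
\label{cover}
Let $\Omega$ be a class of size $d$. Then $[0,1]^2$ is a union of $O((\log B)^{d+1})$ Borel sets $E$ with the following properties. The function $X_\Omega$ has a constant value $X$ on $E$, and \eqref{gap} holds for all $\theta\in\Omega$ with numbers $\eta_\theta>0$ and $0<\rho_\theta\leq 1$ such that
\begin{equation}
\label{density}
\prod_{\theta\in\Omega}\frac{\eta_\theta}{\rho_\theta}\ll\Bigl(\frac XB\Bigr)^{2d}.
\end{equation}
\end{lemma}

One of the sets is that on which $X_\Omega(\al)>B/2$. There $X$ is the power of two in $(B/2,B]$, and we may take $\rho_\theta=c_1$ and $\eta_\theta=1$.

For any other $\al$ we have $X_\Omega(\al)=X\leq B/2$, so there is a non-zero pair $(x,y)\in\mathcal{O}_\Omega^2$ of length at most $X$. It has $x\neq 0$. Hence there are numbers $Y_\theta\in 2^{\mathbb{Z}}$ with
\begin{equation}
\label{shape}
\|(x,y)\|_{\al}\leq X,\qquad Y_\theta/2<|x_\theta|\leq Y_\theta\quad(\theta\in\Omega).
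\end{equation}
Here $Y_\theta\leq X$, because $X$ is also a power of two. By \eqref{norm} the geometric mean $Y$ of the $Y_\theta$ is at least $1$, and so $Y_\theta\geq X^{1-d}$. This leaves $O((\log B)^{d+1})$ choices for $X$ and the $Y_\theta$. For each choice, let $E$ be the set of $\al\in[0,1]^2$ with $X_\Omega(\al)=X$ for which \eqref{shape} has a solution, and put
$$
\rho_\theta=\frac{c_1}{XY},\qquad\eta_\theta=\frac{4X}{Y_\theta B^2}.
$$
Let $\al,\al'\in E$, with corresponding pairs $(x,y)$ and $(x',y')$, and suppose that $|\al-\al'|\leq c_1/(XY)$. Then $y/x=y'/x'$ by Lemma~\ref{cross}, and therefore
$$
|\ell_\theta(\al-\al')|\leq\Bigl|\ell_\theta(\al)-\frac{y_\theta}{x_\theta}\Bigr|+\Bigl|\ell_\theta(\al')-\frac{y'_\theta}{x'_\theta}\Bigr|\leq\eta_\theta.
$$
This is \eqref{gap}. In the product \eqref{density} the $Y_\theta$ cancel against $Y^d$, leaving $(4X^2/(c_1B^2))^d$. Lemma~\ref{cover} is proved.

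\medskip

To deduce Proposition~\ref{moment}, choose one set from Lemma~\ref{cover} for each class, and intersect them. This covers $[0,1]^2$ by $O((\log B)^{2n})$ sets $E$. On each of them $Z(\al)$ has a constant value $Z$, and Lemma~\ref{gaps} with \eqref{density} gives
$$
\meas(E)\ll\Bigl(\frac{Z^2}{B^{2n}}\Bigr)^{2/n}=Z^{4/n}B^{-4}.
$$
So each set contributes $O(B^{-4})$ to the integral, as required.

\section{The error term}
\label{errorterm}

If $n\leq 8$, then $Z(\al)\leq B^n$ gives $Z(\al)^{-1/2}\leq B^{4-n/2}Z(\al)^{-4/n}$. So Lemma~\ref{pointwise} and Proposition~\ref{moment} yield
$$
N(B)\ll H^{n/2}B^{n/2}(\log B)^{2n},
$$
as claimed in Theorem~\ref{mthm}.

For larger $n$ we remove major arcs. Given $0<P\leq B/2$, let $\mathfrak{M}(P)$ be the set of $\al\in[0,1]^2$ for which there are $q\in\mathbb{N}$ and $\mathbf{a}\in\mathbb{Z}^2$ with
$$
\max\{q,\;B^2|q\al-\mathbf{a}|\}\leq P.
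$$
This set is empty if $P<1$. Let $\mathfrak{m}(P)$ be its complement in $[0,1]^2$.

\begin{proposition}
\label{prop-minor}
For $n\geq 9$ and $0<P\leq B/2$ we have
$$
\int_{\mathfrak{m}(P)}|S(\al)|\dd\al\ll H^{n/2}B^{n-4}P^{-\kappa}(\log B)^{2n}.
$$
\end{proposition}

Note that $Z^{-1/2}=Z^{-(1/2-4/n)}Z^{-4/n}$ and $\kappa=\frac{n-1}{2}\bigl(\frac12-\frac4n\bigr)$. So the proposition follows from Lemma~\ref{pointwise}, Proposition~\ref{moment} and the next bound.

\begin{lemma}
\label{minor}
For $\al\in\mathfrak{m}(P)$ we have $Z(\al)\gg P^{(n-1)/2}$.
\end{lemma}

Choose $\theta\neq\theta'$ so that $X_\theta(\al)\leq X_{\theta'}(\al)=X$ are the two smallest of the $n$ factors of $Z(\al)$. Then $Z(\al)\geq X^{n-1}$, and it suffices to show that $X^2\gg P$. This is clear if $X>B/2$, so suppose that $X\leq B/2$.

For each of the one or two classes containing $\theta$ or $\theta'$, take a non-zero pair of length at most $X$. Its first entry is non-zero. For the other classes take the zero pair. After multiplication by the index of the image of $\Phi$, this collection has the form $\Phi(\mathbf{h},\mathbf{k})$. Let $A$ be the integral $n\times 2$ matrix with columns $2M_1\mathbf{h}$ and $2M_2\mathbf{h}$. By \eqref{equiv}, its entries are $O(X)$ and
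$$
|A\al-\mathbf{k}|\ll X/B^2.
$$
By \eqref{diag}, the rows ${}^t\mathbf{v}_\theta A$ and ${}^t\mathbf{v}_{\theta'}A$ are non-zero multiples of $(\theta,1)$ and $(\theta',1)$. So $A$ has rank two, and contains a $2\times 2$ submatrix $A_0$ with $q=|\det A_0|\geq 1$. Multiplying the corresponding two entries of $A\al-\mathbf{k}$ by the integral matrix $qA_0^{-1}$, we find $\mathbf{a}\in\mathbb{Z}^2$ with
$$
\max\{q,\;B^2|q\al-\mathbf{a}|\}\ll X^2.
$$
The left hand side exceeds $P$, since $\al\in\mathfrak{m}(P)$. This proves Lemma~\ref{minor}, and with it Proposition~\ref{prop-minor}.

\section{The main term}
\label{mainterm}

What remains is standard. For $\ga\in\mathbb{R}^2$ write $\langle\ga\rangle=\max\{1,|\ga|\}$, and put
$$
G(q,\mathbf{a})=\frac{1}{q^n}\sum_{\mathbf{b}\bmod q}e\Bigl(\frac{\mathbf{a}\cdot\bQ(\mathbf{b})}{q}\Bigr),\qquad
I(\ga)=\int_{\mathbb{R}^n}W(\mathbf{y})e(\ga\cdot\bQ(\mathbf{y}))\dd\mathbf{y}.
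$$
A star on a sum over $\mathbf{a}\bmod q$ means that $\gcd(a_1,a_2,q)=1$. Modulo $\mathbb{Z}^2$, the set $\mathfrak{M}(P)$ is the union over such $q$ and $\mathbf{a}$ of the squares
\begin{equation}
\label{arcs}
\{\mathbf{a}/q+\ga/B^2:\;q\langle\ga\rangle\leq P\}.
\end{equation}
These are disjoint. Indeed, two distinct centres are at least $1/(qq')$ apart, while the radii add up to $P(q+q')/(qq'B^2)\leq 1/(2qq')$.

\begin{lemma}
\label{poisson}
If $qH\langle\ga\rangle\leq B^{1-\varepsilon}$, then
$$
S(\mathbf{a}/q+\ga/B^2)=B^nG(q,\mathbf{a})I(\ga)+O(1).
$$
\end{lemma}

Put $F(\mathbf{y})=W(\mathbf{y})e(\ga\cdot\bQ(\mathbf{y}))$. By Poisson summation in each residue class modulo $q$, the left hand side equals
$$
\frac{B^n}{q^n}\sum_{\mathbf{k}\in\mathbb{Z}^n}\widehat F\Bigl(\frac{B\mathbf{k}}{q}\Bigr)\sum_{\mathbf{b}\bmod q}e\Bigl(\frac{\mathbf{a}\cdot\bQ(\mathbf{b})+\mathbf{k}\cdot\mathbf{b}}{q}\Bigr).
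$$
The term $\mathbf{k}=\mathbf{0}$ is $B^nG(q,\mathbf{a})I(\ga)$. By \eqref{fourier} with $T=H\langle\ga\rangle$, each other term is $O_A(B^n(B^\varepsilon|\mathbf{k}|)^{-A})$. Taking $A$ large gives the lemma.

\begin{lemma}
\label{integral}
Let $n\geq 5$ and $0\leq\sigma<n/2-2$. Then
$$
\int_{\mathbb{R}^2}\langle\ga\rangle^\sigma|I(\ga)|\dd\ga\ll_\sigma\|\widehat W\|_1\ll H^n,\qquad\text{and}\qquad J_0(W)=\int_{\mathbb{R}^2}I(\ga)\dd\ga.
$$
\end{lemma}

The bound for $\|\widehat W\|_1$ follows from \eqref{fourier}, and trivially $I(\ga)\ll\sup|W|\leq\|\widehat W\|_1$. For an invertible real symmetric matrix $M$ of signature $\tau$, Fresnel's integral \cite[Theorem~7.6.1]{H} gives
$$
\int_{\mathbb{R}^n}W(\mathbf{y})e({}^t\mathbf{y}M\mathbf{y})\dd\mathbf{y}=\frac{e(\tau/8)}{|\det 2M|^{1/2}}\int_{\mathbb{R}^n}\widehat W(\mathbf{u})\,e\bigl(-\tfrac14\,{}^t\mathbf{u}M^{-1}\mathbf{u}\bigr)\dd\mathbf{u}.
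$$
Since $\det M(\ga)=\det M_2\prod_\theta\ell_\theta(\ga)$, it follows that
$$
I(\ga)\ll\|\widehat W\|_1\prod_\theta|\ell_\theta(\ga)|^{-1/2}.
$$
The product is homogeneous of degree $-n/2$. It is integrable over the unit circle, because the $\theta$ are distinct. Polar coordinates now give the first assertion. Next, $I(-\ga)$ is the Fourier transform of the image under $\bQ$ of the measure $W(\mathbf{y})\dd\mathbf{y}$. As $I$ is integrable, this image has a continuous density, whose value at the origin is $\int I$. That value is also the limit defining $J_0(W)$. This proves Lemma~\ref{integral}, and in particular the bound $J_0(W)\ll H^n$ of Theorem~\ref{mthm}.

\begin{lemma}
\label{series}
Let $n\geq 9$ and $0\leq\sigma<\kappa$. Then
$$
\sum_{q=1}^\infty q^\sigma\sumstar_{\mathbf{a}\bmod q}|G(q,\mathbf{a})|<\infty,\qquad\text{and}\qquad
\mathfrak{S}=\sum_{q=1}^\infty\;\sumstar_{\mathbf{a}\bmod q}G(q,\mathbf{a}).
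$$
\end{lemma}

The statement does not involve $W$ or $B$, so we may choose them. Fix a weight with $\int W=1$ and $H=1$. Then $I(0)=1$, and so $\int_{|\ga|\leq 1}|I(\ga)|\dd\ga\gg 1$. Given $T\geq 1$, take $B=4T^2$. The squares \eqref{arcs} for $P=2T$ are disjoint. Hence the squares $\{\mathbf{a}/q+\ga/B^2:|\ga|\leq 1\}$ with $T<q\leq 2T$ are disjoint and lie in $\mathfrak{m}(T)$, modulo $\mathbb{Z}^2$. Lemma~\ref{poisson} applies on them with $\varepsilon=1/2$. By Proposition~\ref{prop-minor},
$$
\sum_{T<q\leq 2T}\;\sumstar_{\mathbf{a}\bmod q}|G(q,\mathbf{a})|\ll B^{4-n}\Bigl(1+\int_{\mathfrak{m}(T)}|S(\al)|\dd\al\Bigr)\ll T^{-\kappa}(\log 2T)^{2n}.
$$
Summing over $T=1,2,4,\dots$ gives the first assertion. By orthogonality,
\begin{equation}
\label{local}
\sum_{q\mid m}\;\sumstar_{\mathbf{a}\bmod q}G(q,\mathbf{a})=m^{2-n}\,\#\{\mathbf{b}\bmod m:\bQ(\mathbf{b})\equiv\mathbf{0}\bmod m\}.
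\end{equation}
The right hand side is multiplicative in $m$, so the inner sum is multiplicative in $q$. The series is therefore an Euler product, and \eqref{local} with $m=p^k$, $k\to\infty$, shows that its factors are the $p$-adic densities. This proves Lemma~\ref{series}.

\medskip

We remark that in \cite{M} the constant $\mathfrak{S}$ is written as a double series. In terms of Ramanujan sums $c_q$, its $(q_1,q_2)$ term is the mean over $\mathbf{b}$ of
$$
q_1\,c_{q_1}(Q_1(\mathbf{b}))\,\mathbf{1}_{q_1\mid Q_2(\mathbf{b})}\,c_{q_2}(Q_2(\mathbf{b})/q_1).
$$
Summing over $q_2\mid m/q_1$ and then over $q_1\mid m$ gives the right hand side of \eqref{local}. Letting $m=k!\to\infty$, we see that the two constants agree.

\begin{proposition}
\label{prop-major}
Let $n\geq 9$, $0\leq\sigma<\kappa$ and $P=B^{1-\varepsilon}/(2H)$. Then
$$
\int_{\mathfrak{M}(P)}S(\al)\dd\al=\mathfrak{S}J_0(W)B^{n-4}+O_\sigma\bigl(1+H^nB^{n-4}P^{-\sigma}\bigr).
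$$
\end{proposition}

Indeed, by \eqref{arcs} and Lemma~\ref{poisson} the integral equals
$$
B^{n-4}\sum_{q=1}^\infty\;\sumstar_{\mathbf{a}\bmod q}G(q,\mathbf{a})\int_{q\langle\ga\rangle\leq P}I(\ga)\dd\ga+O(1).
$$
Outside the range of integration we have $1\leq(q\langle\ga\rangle/P)^\sigma$. Since $\kappa<n/2-2$, Lemmas~\ref{integral} and \ref{series} show that the condition $q\langle\ga\rangle\leq P$ may be dropped at a cost of $O(H^nB^{n-4}P^{-\sigma})$. They also identify the resulting main term, and the proposition follows.

\medskip

Finally, add Propositions~\ref{prop-minor} and \ref{prop-major}, with this value of $P$, with $\varepsilon$ small, and with $\sigma=\kappa-\varepsilon$. The total error is $O(H^{n+\kappa}B^{n-4-\kappa+(\kappa+1)\varepsilon})$. Since $\kappa\leq n$, we obtain \eqref{main} on renaming $\varepsilon$. Theorem~\ref{mthm} is proved.

\section{Sharp cuts}
\label{sharp}

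It remains to deduce Theorem~\ref{thm2}. Fix a smooth $\phi\geq 0$ supported in $[-1,1]$ with $\int\phi=1$. For large $H$, let $w_i^\pm$ be the convolution of $H\phi(H\,\cdot)$ with the indicator function of $[s_i\mp H^{-1},t_i\pm H^{-1}]$, and put $W_\pm(\mathbf{y})=\prod_iw_i^\pm(y_i)$. These weights are admissible in Theorem~\ref{mthm}, and
$$
W_-\leq\mathbf{1}_{\mathcal{P}}\leq W_+,\qquad\int_{\mathbb{R}^n}(W_+-W_-)\ll H^{-1}.
$$
The Fourier transform of $w_i^\pm$ at $u$ is $O(\min\{1,|u|^{-1},H|u|^{-2}\})$, so $\|\widehat W_\pm\|_1\ll(\log H)^n$. Apply Lemma~\ref{integral} to $W=W_+-W_-$. We use $I(\ga)\ll H^{-1}$ for $|\ga|\leq H^{1/4}$, and the case $\sigma=2$ of the lemma for larger $\ga$. This gives
$$
J_0(W_+)-J_0(W_-)\ll H^{-1/2}(\log H)^n\ll H^{-1/3}.
$$
The upper and lower limits in the definition of $J_0(\mathbf{1}_{\mathcal{P}})$ lie between $J_0(W_-)$ and $J_0(W_+)$ for all large $H$. Hence the limit exists, and $J_0(W_\pm)=J_0(\mathbf{1}_{\mathcal{P}})+O(H^{-1/3})$.

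The number of zeros in $B\mathcal{P}$ lies between the counts weighted by $W_-$ and by $W_+$. By Theorem~\ref{mthm} it is
$$
\mathfrak{S}J_0(\mathbf{1}_{\mathcal{P}})B^{n-4}+O\bigl(H^{-1/3}B^{n-4}+H^{2n}B^{n-4-\kappa+\varepsilon}\bigr).
$$
The choice $H=B^{\kappa/(4n)}$ gives Theorem~\ref{thm2}.

\end{document}
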